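\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=2cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{assu}[Thm]{Assumptions}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathsf A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\m}{\mathfrak m}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}

\begin{document}
\title{Edge universality for one-dimensional Riesz gases\\ at critical and low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
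\maketitle

\begin{abstract}
We study $N$ particles on the line with Riesz repulsion $|x|^{-s}$, $0<s<1$, confined by a smooth uniformly convex potential. At high temperature, the largest particle is known to behave like a maximum of independent variables. We determine its behaviour when the edge is strongly correlated. For inverse temperatures of order $N^{-2s/(3+s)}$, it fluctuates on the scale $N^{-2/(3+s)}$ and converges to a law $\mathrm{TW}_{s,\beta}$ that does not depend on the potential. This law is a Riesz analogue of the Tracy--Widom distribution. We construct the whole limiting edge process and compute both tails of $\mathrm{TW}_{s,\beta}$, which have exponents $(3-s)/2$ and $3$, with their exact constants. At all lower temperatures the fluctuations are Gaussian, with a universal covariance. This gives the exact fluctuation exponent of the harmonically confined Riesz gas, previously estimated by simulation. The proofs use maximum principles and a rigidity estimate around the ground state.
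\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Setting of the problem}

Fix $s\in(0,1)$ and put
\[
g(x)=\frac{|x|^{-s}}{s},\qquad \sigma=\frac{1+s}{2}\in\Big(\frac12,1\Big).
\]
The Riesz gas with potential $V$ and inverse temperature $\beta_N$ is the probability measure
\begin{equation}\label{eq:gas}
\mathrm d\P_N=\frac1{\mathcal Z_N}e^{-\beta_NH_N(x)}\dd x,\qquad
H_N(x)=\sum_{i<j}g(x_i-x_j)+N\sum_{i=1}^NV(x_i).
\end{equation}
We label the particles so that $x_{\max}=x_1>x_2>\dots>x_N$.

In the high temperature regime $\beta_N\asymp 1/N$, the edge does not feel the correlations. Lambert \cite{Lam} proved that $x_{\max}$ has Gumbel fluctuations, and Dworaczek Guera and Memin \cite{DM} showed that its right large deviations are those of independent particles. Both works treat the log gas, $g=-\log|\cdot|$, and the Riesz gas side by side. For the log gas one also knows what happens when the correlations do reach the edge: $x_{\max}$ follows the Tracy--Widom law $\mathrm{TW}_\beta$. That law was found through determinantal formulas and tridiagonal matrices, and neither is available for $s>0$. The purpose of this paper is to construct its counterpart for the Riesz gas and to prove that it is universal.

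\begin{assu}\label{assu}
The potential $V$ belongs to $\mathcal C^\infty(\R)$ and $\inf_\R V''>0$.
\end{assu}

These assumptions are in force throughout. The equilibrium measure is the probability measure minimizing $\frac12\iint g(x-y)\dd\mu\dd\mu+\int V\dd\mu$. It is supported on an interval $[E_-,E_+]$, and its density satisfies $\rho(x)\sim c_V(E_+-x)^\sigma$ as $x\uparrow E_+$, with $c_V>0$ (Lemma \ref{lem:eq}). The distance between particles at the edge, and the inverse temperature measured at that distance, are therefore
\begin{equation}\label{eq:scales}
\ell_N=(\pi c_VN)^{-2/(3+s)},\qquad b_N=\beta_N\ell_N^{-s}.
\end{equation}
We call the temperature \emph{critical} if $b_N\to\beta\in(0,\infty)$, and \emph{low} if $b_N\to\infty$. On ordered configurations $H_N$ is strictly convex. Its unique minimizer $x_1^*>\dots>x_N^*$ is called the \emph{ground state}.

\subsection{Notation}

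We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\le CY$, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. Unless stated otherwise, constants depend only on $s$, $V$ and a positive lower bound for $b_N$, and $N$ is large. For a sequence $v$ we set $v_{ij}=v_j-v_i$ and $h_a(v)=v_{a+1}-v_a$. For $1\le k\le N$ we set
\[
\hat k=\min(k,N+1-k),\qquad d_k=\hat k^{1/(1+\sigma)}.
\]
The identity $1+s=2\sigma$ is used without comment. For $a>0$, define
\[
\Delta(v;a)=g(a+v)-g(a)-g'(a)v=v^2\int_0^1(1-\tau)g''(a+\tau v)\dd\tau\qquad(v>-a),
\]
and $\Delta(v;a)=+\infty$ for $v\le -a$. This function is nonnegative, convex in $v$ and nonincreasing in $a$.

\subsection{Main results}

We first describe the edge at zero temperature.

\begin{Thm}[Ground state at the edge]\label{thm:ground}
There is a unique sequence $0=\zeta_1<\zeta_2<\cdots$ such that
\begin{equation}\label{eq:zeta}
\frac{2}{(\zeta_{a+1}-\zeta_a)^{1+s}}=\sum_{j\ne a,a+1}\bigg|\frac1{|\zeta_a-\zeta_j|^{1+s}}-\frac1{|\zeta_{a+1}-\zeta_j|^{1+s}}\bigg|\qquad(a\ge1)
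\end{equation}
and $h_a(\zeta)\sim\pi\big(\pi(1+\sigma)a\big)^{-\sigma/(1+\sigma)}$ as $a\to\infty$. For every $k$, $(x_1^*-x_k^*)/\ell_N\to\zeta_k$.
\end{Thm}

Equation \eqref{eq:zeta} says that all particles feel the same force. At $s=0$ it is solved by the zeros of the Airy function, reflected and shifted.

The energy of a finitely supported displacement $u=(u_k)_{k\ge1}$ of $\zeta$ is
\[
\cH(u)=\sum_{1\le i<j}\Delta(u_{ij};\zeta_{ij}).
\]
Let $\Q_\beta^K$ be the law under which $u_j=0$ for $j>K$ and $(u_1,\dots,u_K)$ has density proportional to $e^{-\beta\cH(u)}$. It depends only on $s$, $\beta$ and $K$. The following theorem is the main result of the paper.

\begin{Thm}[Edge universality]\label{thm:main}
For every $\beta>0$, the measures $\Q^K_\beta$ converge weakly on $\R^{\mathbb N}$, as $K\to\infty$, to a probability measure $\Q_\beta$. If $b_N\to\beta$, then for every $m\ge1$,
\[
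\Big(\frac{x_1^*-x_k}{\ell_N}\Big)_{k\le m}\longrightarrow(\zeta_k+u_k)_{k\le m},\qquad u\sim\Q_\beta,
\]
in distribution and with all moments. In particular $(x_{\max}-x_1^*)/\ell_N$ converges to the law $\mathrm{TW}_{s,\beta}$ of $-u_1$, which does not depend on $V$.
\end{Thm}

The large deviations of this law are explicit.

\begin{Thm}[Tails]\label{thm:tails}
Let $\chi$ have law $\mathrm{TW}_{s,\beta}$. As $t\to+\infty$,
\[
-\log\P(\chi>t)\sim\beta\, c_+t^{(3-s)/2},\qquad -\log\P(\chi<-t)\sim\beta\, c_-t^3,
\]
where
\[
c_+=\frac{\Gamma(\sigma)\Gamma(1+\sigma)}{\pi(1-\sigma)(2-\sigma)\Gamma(2\sigma)},\qquad
c_-=\frac{\Gamma(1+\sigma)^2}{6\pi\,\Gamma(2\sigma)\sin(\pi\sigma)}.
\]
\end{Thm}

At $s=0$ these formulas give $c_+=2/3$ and $c_-=1/24$, the constants of $\mathrm{TW}_\beta$ \cite{RRV}. They also show that the laws $\mathrm{TW}_{s,\beta}$ are pairwise distinct up to affine maps, and that none of them is a Tracy--Widom, Gumbel or Gaussian law.

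Let $\A^K$ be the Hessian of $\cH$ at $u=0$ in the variables $u_1,\dots,u_K$.

\begin{Thm}[Low temperature]\label{thm:low}
The limits $G_s(i,j)=\lim_{K\to\infty}(\A^K)^{-1}_{ij}$ exist and are finite, and $G_s(1,1)>0$. If $b_N\to\infty$ at any rate, then for every $m\geq 1$,
\[
\Big(\frac{\sqrt{b_N}}{\ell_N}\,(x_k-x_k^*)\Big)_{k\le m}
\]
converges, in distribution and with all moments, to the centered Gaussian vector with covariance $G_s$.
\end{Thm}

The model of \cite{ADK,K22} has energy $\frac12\sum X_i^2+J\sum_{i<j}|X_i-X_j|^{-s}$ and a temperature independent of $N$. In the variables $x_i=N^{-1/(2+s)}X_i$ it is \eqref{eq:gas} with $V(x)=x^2/(2sJ)$ and $\beta_N$ proportional to $N^{-s/(2+s)}$. Hence $b_N$ is proportional to $N^{s(1+s)/((2+s)(3+s))}$, and Theorem \ref{thm:low} applies.

\begin{Cor}[Harmonically confined Riesz gas]\label{cor}
In this model $x_{\max}$ is asymptotically Gaussian. Its standard deviation is asymptotic to a positive constant times $N^{-\eta_s}$, where
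\[
\eta_s=\frac{s^2+5s+8}{2(s+2)(s+3)}.
\]
\end{Cor}

Theorems \ref{thm:main} and \ref{thm:low} rest on the following estimate.

\begin{Thm}[Rigidity]\label{thm:rigid}
Suppose that $\inf_Nb_N>0$. There are $C,\delta>0$ such that, for large $N$ and all integers $0\le K<N/2$,
\[
\E\max_{K<k\le N-K}|x_k-x_k^*|\le C\,\frac{\ell_N}{\sqrt{b_N}}\,(1+K)^{-\delta}.
\]
\end{Thm}

\begin{Rem}
\begin{itemize}
\item Since moments converge, $x_{\max}$ may also be centered at its mean. We prove that $x_1^*\to E_+$, but we do not claim that $x_1^*$ can be replaced by $E_+$. Heuristically, the discreteness of the gas moves the edge by an amount of order $N^{s-1}$, which exceeds $\ell_N$ when $s>\sqrt2-1$.
\item Up to subsequences, the results cover every sequence with $\beta_N\gtrsim N^{-2s/(3+s)}$. The regime $b_N\to0$ and nonconvex potentials are not treated here.
\end{itemize}
\end{Rem}

\subsection{Comparison with the literature}

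\paragraph{The edge of the log gas and of the Coulomb gas.}
The Tracy--Widom law was found in \cite{TW} and extended to all $\beta>0$ by Ram\'irez, Rider and Vir\'ag \cite{RRV}. Its universality in the potential was proved in \cite{BEY,KRV,BFG}. The Gaussian limit at $\beta=\infty$ is studied in \cite{DE,GK}. The other solvable interaction on the line is the Coulomb one, $s=-1$, for which the force between two particles does not depend on their distance. Its edge is described in \cite{DKMSS,CGJ}.

\paragraph{Riesz gases.}
The closest work is that of Kethepalli, Kulkarni, Kundu, Majumdar, Mukamel and Schehr \cite{K22}. For the harmonic potential they computed the macroscopic large deviation functions of $x_{\max}$, and found that these vanish at the edge with exponents $3$ and $(3-s)/2$. Theorem \ref{thm:tails} recovers these exponents at the microscopic scale. They studied the typical fluctuations numerically and left their analytic determination open. They also observed that the Hessian at the ground state predicts $\eta_s$ well. For $0<s<1$, Theorem \ref{thm:low} justifies this approximation and Corollary \ref{cor} identifies the exponent and the limit law.

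Away from the edge, Boursier \cite{Bo1,Bo2} used convexity to prove optimal local laws and the existence of a microscopic limit on the circle. Peilen and Serfaty \cite{PS} proved bulk local laws in all dimensions. To our knowledge, no limit theorem for $x_{\max}$ was known for any $s\in(0,1)$ at critical or low temperature, even for a quadratic potential.

\paragraph{Methods.}
Conditioning on the particles away from the edge, and comparing the resulting local measures, is the strategy of Bourgade, Erd\H os and Yau \cite{BEY}. We make the comparison by monotonicity. The joint use of monotonicity in the positions and in the gaps is inspired by the work of Aggarwal and Huang on the Airy line ensemble \cite{AH}. The rigidity proof borrows integration by parts from Stein's method, and the Caccioppoli and Morrey arguments from elliptic regularity.

\subsection{Outline of the proofs}

\subsubsection{Outline of the proof of Theorems \ref{thm:ground} and \ref{thm:rigid}}

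Let $u_k=(x_k^*-x_k)/\ell_N$ and $M=\E\max_k|u_k|$.
\begin{itemize}
\item[1-] The gaps of the ground state obey a maximum principle. Two explicit barriers determine them up to a small relative error, and this gives Theorem \ref{thm:ground}.
\item[2-] Since $g$ is homogeneous, the Hessian at the ground state acts explicitly on the ground state itself. This cancels the singular part of its action on smooth functions of the positions. We can then invert it approximately with the Poisson kernel of the fractional Laplacian.
\item[3-] We test the Gibbs measure against this inverse and control the nonlinear terms by a local energy estimate. This gives $\E|u_k|\lesssim(b_N^{-1/2}+M)\hat k^{-\delta}$ away from the edges.
\item[4-] Monotonicity carries the estimate up to the edges and closes the bound on $M$.
\end{itemize}

\subsubsection{Outline of the proof of Theorems \ref{thm:main}, \ref{thm:tails} and \ref{thm:low}}

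By monotonicity and rigidity, freezing the particles with $\hat k>K$ at their ground state positions moves the others by $O(K^{-\delta})$. For fixed $K$, the frozen model converges by Theorem \ref{thm:ground}. The right tail is produced by a single particle. The left tail is produced by a collective displacement, whose cost is computed by a Wiener--Hopf factorization.

\paragraph{Outline of the paper.}
Section \ref{sec:ground} treats the ground state and Section \ref{sec:rigid} proves rigidity. Section \ref{sec:limit} establishes the limit theorems, and Section \ref{sec:tails} computes the tails.

\section{The ground state: proof of Theorem \ref{thm:ground}}\label{sec:ground}

\subsection{Equilibrium measure and edge units}

For $f$ bounded, compactly supported and $\mathcal C^2$ near $x$, let
\[
\Lambda f(x)=\mathrm{p.v.}\int_\R g''(x-y)\big(f(x)-f(y)\big)\dd y=-(g*f)''(x).
\]
This operator is a positive multiple of the fractional Laplacian of order $2\sigma$. We use three classical facts, all valid for $|x|<1$.
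\begin{itemize}
\item[(a)] The potential $g*(1-x^2)_+^{\sigma-1}$ is constant \cite{Lan}.
\item[(b)] Let $C_n$ be the Gegenbauer polynomials, orthogonal for the weight $(1-x^2)^\sigma$. Then $\Lambda[(1-x^2)_+^\sigma C_n]=\lambda_nC_n$, where $\lambda_n$ is a fixed positive multiple of $\Gamma(n+1+2\sigma)/n!$ \cite{ABBM}.
\item[(c)] For $w>1$, $\Lambda[(1-x^2)_+^\sigma/(w-x)]=\lambda_0(w-1)^\sigma(w+1)^\sigma(w-x)^{-2-s}$. This is M.~Riesz's formula for the Poisson kernel of the interval \cite{Lan}.
\end{itemize}
By analytic continuation, (c) holds with principal branches for all $w\notin[-1,1]$ with $\operatorname{Im}w\ge0$.

\begin{Lem}\label{lem:eq}
The equilibrium measure has density $\rho(x)=q(x)\big((E_+-x)(x-E_-)\big)_+^\sigma$, where $q$ is smooth and positive on $[E_-,E_+]$. On this interval $(g*\rho)'+V'=0$.
\end{Lem}

\begin{proof}
For an interval $I=[e_-,e_+]$ let $\omega_I=((e_+-x)(x-e_-))_+$. The Gegenbauer coefficients of $V''$ on $I$ decay faster than any power. So (b) gives $q_I\in\mathcal C^\infty(I)$, depending continuously on $I$, such that $\rho_I=q_I\omega_I^\sigma$ solves $\Lambda\rho_I=V''$ in $I$. Since $\Lambda\omega_I^\sigma=\lambda_0$, the maximum principle gives $\min_IV''\le\lambda_0q_I\le\max_IV''$.

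The function $U=g*\rho_I+V$ is $\mathcal C^1$ on $\R$, because $\sigma>s$. It is affine on $I$ and convex on each side of $I$. By (a),
\[
\int_I(g*\rho_I)'\,\omega_I^{\sigma-1}=\int_I\rho_I'\,(g*\omega_I^{\sigma-1})=0.
\]
So $U$ is constant on $I$ exactly when $\int_IV'\omega_I^{\sigma-1}=0$. There is one such interval of each length. It depends continuously on the length and contains the minimum point of $V$. Along this family the mass of $\rho_I$ goes from $0$ to $\infty$, so we can choose it equal to $1$. Then $U$ is constant on $I$ and larger outside, and these conditions characterize the equilibrium measure.
\end{proof}

From now on we use the variable $y=\big(\frac12(E_++E_-)-x\big)/\ell_N$. The particles become $y_1<\dots<y_N$ and the ground state becomes $z_1<\dots<z_N$. The support becomes $[-R,R]$, with $R^{1+\sigma}\asymp N$. The density of the gas is proportional to $e^{-H/T}$, where
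\[
T=\frac1{b_N},\qquad H(y)=\sum_{i<j}g(y_{ij})+\sum_kW(y_k),\qquad W(y)=N\ell_N^sV(x).
\]
We have
\begin{equation}\label{eq:W}
W''\gtrsim R^{-\sigma}\ \text{ on }\R,\qquad |W^{(m)}|\lesssim R^{2-\sigma-m}\ \text{ on }[-2R,2R]\quad(1\le m\le3).
\end{equation}
Put $d(y)=R-|y|$ and $\omega(y)=(R^2-y^2)_+/R$. The equilibrium density of mass $N$ is $\varrho(y)=N\ell_N\rho(x)$. On $(-R,R)$ it satisfies
\begin{equation}\label{eq:rho}
\varrho=\kappa\,\omega^\sigma,\qquad \kappa\asymp1,\qquad|\kappa^{(m)}|\lesssim R^{-m}\ \ (m\le3),\qquad(g*\varrho)'=-W',\qquad\Lambda\varrho=W''.
\end{equation}
By the choice of $\ell_N$, $\varrho=\pi^{-1}d^\sigma(1+O(d/R))$ for $y\le0$. Identity (c) becomes
\begin{equation}\label{eq:poisson}
\Lambda\Big[\frac{\omega^\sigma}{w-\cdot}\Big](y)=\frac{\Omega(w)}{(w-y)^{2+s}},\qquad\Omega(w)=\lambda_0R^{-\sigma}(w-R)^\sigma(w+R)^\sigma.
\end{equation}

\subsection{A maximum principle for the gaps}

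For an increasing sequence $y$ define
\[
F_k(y)=\sum_{j\ne k}g'(y_k-y_j),\qquad
\Lambda_a(y)=\frac2{h_a(y)^{2+s}}-\frac1{h_a(y)}\sum_{j\ne a,a+1}\int_{y_a}^{y_{a+1}}g''(t-y_j)\dd t.
\]
For finite sequences, $\Lambda_a=-(F_{a+1}-F_a)/h_a$. The ground state satisfies $F_k(z)=-W'(z_k)$, so $\Lambda_a(z)$ is the mean of $W''$ over $[z_a,z_{a+1}]$. The quantity $\Lambda_a$ also makes sense for infinite sequences with $\sum_j(1+|y_j|)^{-2-s}<\infty$, and \eqref{eq:zeta} reads $\Lambda_a(\zeta)=0$.

\begin{Lem}[Gap comparison]\label{lem:gap}
Suppose that $h_j(y)\le\lambda h_j(y')$ for all $j$, with equality for $j=a$. Then $\Lambda_a(y)\le\lambda^{-2-s}\Lambda_a(y')$. The inequality is strict unless $h_j(y)=\lambda h_j(y')$ for all $j$.
\end{Lem}

\begin{proof}
$\Lambda_a$ is homogeneous of degree $-2-s$. It is strictly increasing in each $h_j$ with $j\ne a$, because $g''$ decreases with the distance.
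\end{proof}

We next evaluate $F_k$ and $\Lambda_a$ on quantiles. Call a bounded density $\nu$ of mass $N$ on $(-R,R)$ \emph{admissible} if it is positive and $\mathcal C^2$, if $|\nu^{(m)}|\lesssim\nu d^{-m}$ for $m=1,2$, and if the mass between $y$ and the nearest endpoint is $\asymp\nu(y)d(y)$. Its quantiles $\gamma_k^\nu$ are defined by $\int_{-R}^{\gamma_k^\nu}\nu=k-\frac12$.

\begin{Lem}[Quantile configurations]\label{lem:quant}
Let $\nu$ be admissible. With $\nu$ and $d$ evaluated at $\gamma^\nu_k$ in the error terms,
\[
F_k(\gamma^\nu)=(g*\nu)'(\gamma^\nu_k)+O\Big(\frac{\nu^s}{d}\Big),\qquad
\Lambda_k(\gamma^\nu)=\frac1{h_k(\gamma^\nu)}\int_{\gamma^\nu_k}^{\gamma^\nu_{k+1}}\Lambda\nu+O\Big(\frac{\nu^s}{d^2}\Big).
\]
The constants depend only on $s$ and on the admissibility constants.
\end{Lem}

\begin{proof}
Let $X:[0,N]\to[-R,R]$ be the inverse of $y\mapsto\int_{-R}^y\nu$, and let $\bar t=\min(t,N-t)$. Admissibility gives $X'\asymp d(X)/\bar t$ and $|X^{(m)}|\lesssim d(X)\bar t^{-m}$ for $m\le3$. Fix $k$ and let $t\in[k-\frac12,k+\frac12]\cap[\frac12,N-\frac12]$. On $[t-\hat k/8,t+\hat k/8]$ we then have $d(X)\asymp d$ and $\nu(X)\asymp\nu$, where $\nu d\asymp\hat k$.

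Take a fixed smooth even cutoff and dilate it to a function $\vartheta$ that equals $1$ on $[-\hat k/16,\hat k/16]$ and vanishes outside $[-\hat k/8,\hat k/8]$. Set
\begin{align*}
\Psi(t,n)&=\vartheta(n)\big[g'(X(t)-X(t+n))+g'(X(t)-X(t-n))\big],\\
\Xi(t,p)&=\big(1-\vartheta(p-t)\big)\,g'(X(t)-X(p)),\\
\mathcal E(t)&=\Big[\sum_{n\ge1}\Psi(t,n)-\int_0^\infty\Psi(t,n)\dd n\Big]+\Big[\sum_{j=1}^N\Xi(t,j-\tfrac12)-\int_0^N\Xi(t,p)\dd p\Big].
\end{align*}
Then $\mathcal E(j-\frac12)=F_j(\gamma^\nu)-(g*\nu)'(\gamma_j^\nu)$ for $j=k,k+1$. Here the principal values in the index and in the position agree because $s<1$.

Write $\Psi=\vartheta(n)n^{-1-s}(q(t,n)-q(t,-n))$ with $q(t,n)=(\int_0^1X'(t+\tau n)\dd\tau)^{-1-s}$. The derivatives of $q$ of order $m\le2$ are $O(\nu^{1+s}\hat k^{-m})$. Therefore
\[
|\partial_t^i\partial_n^j\Psi|\lesssim\nu^{1+s}\hat k^{-1-i}n^{-s-j}\qquad(i,j\in\{0,1\}).
\]
We use $|\sum_{n\geq1} f(n)-\int_0^\infty f|\le\int_0^1|f|+\int_1^\infty|f'|$. It shows that the $i$-th derivative of the first bracket is $O(\nu^{1+s}\hat k^{-1-i})$.

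On the support of $\Xi$ we have $|X(t)-X(p)|\gtrsim d$. Since $g'$ and $g''$ are monotone on each half-line, the total variation of $p\mapsto\partial_t^i\Xi$ is $O(d^{-1-s}\hat k^{-i})$. This bounds the $i$-th derivative of the second bracket.

Altogether $|\mathcal E|\lesssim\nu^s/d$ and $|\mathcal E'|\lesssim\nu^s/(d\hat k)$. Since $h_k(\gamma^\nu)\asymp d/\hat k$, both claims follow.
\end{proof}

\subsection{Barriers}

Write $\gamma=\gamma^\varrho$, so that $d(\gamma_k)\asymp d_k$. Fix $\theta$ and define $\varepsilon_k$ by
\[
1-\sigma<\theta<\min(\sigma,2-2\sigma^2),\qquad\varepsilon_k=d_k^{-\theta}+R^{\sigma-1}.
\]

\begin{Prop}[Gaps of the ground state]\label{prop:gaps}
Uniformly in the indices,
\[
|z_k-\gamma_k|\lesssim R^\sigma,\qquad h_a(z)\asymp d_a^{-\sigma},\qquad h_a(z)=h_a(\gamma)\big(1+O(\varepsilon_a)\big).
\]
\end{Prop}

\begin{proof}
\emph{Step 1: positions.} Lemma \ref{lem:quant} gives $F_k(\gamma)+W'(\gamma_k)=O(1)$. If $k$ maximizes $z_k-\gamma_k$, then $F_k(z)\ge F_k(\gamma)$, because $g'$ increases on each half-line. Hence $W'(z_k)-W'(\gamma_k)\le C$, and \eqref{eq:W} gives $z_k-\gamma_k\le CR^\sigma$. The lower bound is symmetric.

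\emph{Step 2: two densities.} Let $B$ be a large constant, and let $R$ be large in terms of $B$. In Steps 2 and 3, implicit constants do not depend on $B$. Put
\[
\phi(t)=\Big(1+\frac tB\Big)^{-\theta}=\frac{\sin\pi\theta}{\pi}B^\theta\int_B^\infty\frac{(\eta-B)^{-\theta}}{t+\eta}\dd\eta,\qquad
p(y)=\omega(y)^\sigma\big[a_+\phi(R-y)+a_-\phi(R+y)\big].
\]
Here $a_\pm=\kappa(\pm R)+o(1)$ are chosen so that the bracket equals $\kappa$ at $y=\pm R$. Apply \eqref{eq:poisson} with $w=R+\eta$, and its mirror image. Since $\Omega(R+\eta)\gtrsim\eta^\sigma$, keeping only $\eta\ge d+B$ gives
\begin{equation}\label{eq:gain}
\Lambda p\gtrsim B^\theta(d+B)^{-\sigma-\theta}.
\end{equation}
Define
\[
\nu^-=m_-(\varrho-p),\qquad\nu^+=m_+\big(\varrho+p+B^\sigma\mathbf 1_{(-R,R)}\big),
\]
where $m_\pm=1+O_B(R^{-\theta})$ normalize the masses to $N$.

For $y\geq0$ we have $(\varrho-p)/\omega^\sigma=a_+(1-\phi(d))+O(d/R)$, and the $m$-th derivative of the remainder is $O(R^{-m})$. Also $1-\phi(d)\asymp d/(d+B)$. The main term thus dominates when $d\le cR$ for a small constant $c$, while $p=o(\varrho)$ when $d\ge cR$. The same holds for $y\le0$. It follows that $\nu^\pm$ are admissible uniformly in $B$, with
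\[
\nu^-\asymp\frac{d^{1+\sigma}}{d+B},\qquad\nu^+\asymp(d+B)^\sigma .
\]

\emph{Step 3: they are barriers.} Let $\gamma^\pm$ be the quantiles of $\nu^\pm$, and let $w_a^\pm$ be the mean of $W''$ over $[\gamma_a^\pm,\gamma_{a+1}^\pm]$. We claim that, for $B$ large,
\begin{equation}\label{eq:barrier}
\Lambda_a(\gamma^-)\le m_-w_a^-,\qquad\Lambda_a(\gamma^+)\ge m_+w_a^+\qquad(1\le a<N).
\end{equation}
We compare the error $\nu^s/d^2$ in Lemma \ref{lem:quant} with the contribution of the terms added to $\varrho$.

If $d\ge B$, the error is $O(d^{s\sigma-2})=O(d^{-\sigma-\theta})$ for both densities, and \eqref{eq:gain} dominates it.

Next consider $\nu^-$ with $d\le B$. The error is $O(B^{-s}d^{s(1+\sigma)-2})$, which decreases in $d$. All quantiles have $d\gtrsim B^{1/(2+\sigma)}$, so the error is $O(B^{-(1+2\sigma)/(2+\sigma)})$. This is $o(B^{-\sigma})$ because $\sigma<1$, and \eqref{eq:gain} dominates again.

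Finally consider $\nu^+$ with $d\le B$. Here $\Lambda(B^\sigma\mathbf 1_{(-R,R)})\ge B^\sigma d^{-1-s}$. The ratio of the error to this quantity is $O((B^\sigma d)^{s-1})=O(\hat a^{s-1})$. This settles all indices with $\hat a>a_0$, where $a_0$ does not depend on $B$. For the others we may assume $a\le a_0$, by symmetry. As $R\to\infty$ and then $B\to\infty$, we have $B^\sigma(\gamma_j^+-\gamma_1^+)\to j-1$ for each $j$. Moreover $B^\sigma(\gamma_j^+-\gamma_1^+)\gtrsim j^{1/(1+\sigma)}$ for $j\ge2$. By dominated convergence, $B^{-\sigma(2+s)}\Lambda_a(\gamma^+)$ tends to the value of $\Lambda_a$ on $(1,2,3,\dots)$. That sum telescopes to $a^{-1-s}>0$. Since $w_a^+=O(R^{-\sigma})$, this proves \eqref{eq:barrier}.

\emph{Step 4: conclusion.} Now fix $B$. For $d\ge1$ we have $\nu^\pm=\varrho\,(1+O(d^{-\theta}))$. Integrating from the nearest endpoint gives $|\gamma_k^\pm-\gamma_k|\lesssim d_k^{1-\theta}\lesssim R^\sigma$, and then
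\[
h_a(\gamma^\pm)\asymp d_a^{-\sigma},\qquad h_a(\gamma^\pm)=h_a(\gamma)\big(1+O(d_a^{-\theta})\big).
\]
By Step 1 and \eqref{eq:W}, $m_\pm w_a^\pm=\Lambda_a(z)(1+O(R^{\sigma-1}))$. Let $\lambda=\max_jh_j(z)/h_j(\gamma^-)$ be attained at $a$. Lemma \ref{lem:gap} and \eqref{eq:barrier} give
\[
0<\Lambda_a(z)\le\lambda^{-2-s}(1+CR^{\sigma-1})\Lambda_a(z),
\]
so $\lambda\le1+CR^{\sigma-1}$. In the same way $\max_jh_j(\gamma^+)/h_j(z)\le1+CR^{\sigma-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ground}]
By Proposition \ref{prop:gaps}, every subsequence has a further subsequence along which $z_k-z_1\to\zeta_k$ for all $k$. Since $\gamma_k+R\to(\pi(1+\sigma)(k-\frac12))^{1/(1+\sigma)}$, the gaps of $\zeta$ have the stated asymptotics. We also have $z_j-z_1\asymp j^{1/(1+\sigma)}$ for $2\le j\le N$, and $2+s>1+\sigma$. Dominated convergence therefore gives $\Lambda_a(\zeta)=\lim\Lambda_a(z)=0$.

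Let $\zeta,\zeta'$ be two solutions. Their gap ratios tend to $1$. If $\sup_jh_j(\zeta)/h_j(\zeta')>1$, the supremum is attained, and Lemma \ref{lem:gap} gives $0<0$. Exchanging the roles of the two solutions, we get $\zeta=\zeta'$.
\end{proof}

The points $z_k$ need not lie in $[-R,R]$, so we will use an affine copy of them. Let $\xi_k=\alpha z_k+\alpha'$, with $\xi_1=\gamma_1$ and $\xi_N=\gamma_N$. Proposition \ref{prop:gaps} gives $\alpha=1+O(R^{\sigma-1})$ and $|\xi_k-z_k|\lesssim R^\sigma$. Summing the gaps from the nearest end gives $|\xi_k-\gamma_k|\lesssim d_k\varepsilon_k$, and
\begin{equation}\label{eq:xi}
d(\xi_k)\asymp d_k,\qquad h_k(\xi)\asymp d_k^{-\sigma},\qquad\int_{\xi_k}^{\xi_{k+1}}\varrho=1+O(\varepsilon_k).
\end{equation}

\section{Rigidity: proof of Theorem \ref{thm:rigid}}\label{sec:rigid}

In this section $T\lesssim1$. We set
\[
u=y-z,\qquad\cM=\max_k|u_k|,\qquad M=\E\cM,\qquad\m=\sqrt T+M.
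\]
Since $\nabla H(z)=0$,
\begin{equation}\label{eq:bregman}
H(z+u)-H(z)=\sum_{i<j}\Delta(u_{ij};z_{ij})+\sum_k\big[W(z_k+u_k)-W(z_k)-W'(z_k)u_k\big].
\end{equation}
For real $K\ge0$ let $I_K=\{k:\hat k\le K\}$. Let $\P^K$ be the Gibbs measure of $(u_k)_{k\in I_K}$ when $u_j$ is frozen at $0$ for $j\notin I_K$. For $K\ge N$ it is the law of $u$ under $\P_N$.

\subsection{Monotonicity and an a priori bound}

We use two standard results. The first is Borell's lemma \cite{Bor}: under a log-concave law, such as that of $u$, the $L^p$ norm of a seminorm is at most $Cp$ times its $L^1$ norm.

The second is the Holley--Preston inequality \cite{Pre,KR}: if two probability densities on $\R^n$ satisfy $p(u\wedge v)\tilde p(u\vee v)\ge p(u)\tilde p(v)$ for all $u,v$, then $\tilde p$ stochastically dominates $p$. It applies when
\[
p\propto\exp\Big(-\sum_{i<j}f_{ij}(u_{ij})-\sum_if_i(u_i)\Big)
\]
with convex $f_{ij}:\R\to(-\infty,+\infty]$, and $\tilde p$ is obtained from $p$ by adding a nonincreasing function to each $f_i$. It also applies when convex terms of the $f_i$ are translated to the right.

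\begin{Lem}[Comparison]\label{lem:mono}
Let $K'\le K$, $\varepsilon\ge0$ and $u^0\sim\P^{K'}$. Condition $\P^K$ on $(u_j)_{j\notin I_{K'}}$. If these values are all at most $\varepsilon$, then $u$ is stochastically dominated by $u^0+\varepsilon$. If they are all at least $-\varepsilon$, then $u$ dominates $u^0-\varepsilon$. Consequently, if $f$ is monotone and $1$-Lipschitz for the supremum norm,
\begin{equation}\label{eq:mono}
|\E^Kf-\E^{K'}f|\le\E^K\max_{j\notin I_{K'}}|u_j|.
\end{equation}
The same statements hold for the measures $\Q_\beta^K$.
\end{Lem}

\begin{proof}
The conditional law of $u$ and the law of $u^0+\varepsilon$ have the same pair interactions inside $I_{K'}$. Their one-body terms come from $W$ and from the particles outside $I_{K'}$, and they are convex. Each such term for $u^0+\varepsilon$ is a translate to the right of the corresponding term for $u$. The second statement is symmetric.
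\end{proof}

For $i<j$ define
\[
J_{ij}=g'(z_{ij}+u_{ij})-g'(z_{ij}),\quad e_{ij}=J_{ij}u_{ij},\qquad J_k=W'(z_k+u_k)-W'(z_k),\quad e_k=J_ku_k.
\]
Both $e_{ij}$ and $e_k$ are nonnegative. We have
\begin{gather}
|u_{ij}|\lesssim(z_{ij}^{2+s}e_{ij})^{1/2}+z_{ij}^{1+s}e_{ij},\qquad
z_{ij}|J_{ij}|\lesssim(z_{ij}^{-s}e_{ij})^{1/2}+e_{ij},\label{eq:elem1}\\
|J_{ij}-g''(z_{ij})u_{ij}|\lesssim e_{ij}/z_{ij},\qquad|J_k-W''(z_k)u_k|\lesssim e_k/R.\label{eq:elem2}
\end{gather}
By scaling, the first three inequalities reduce to $z_{ij}=1$. Then $J=1-(1+u)^{-1-s}$, and it suffices to check the limits $u\to-1$, $0$ and $\infty$. The last inequality follows from \eqref{eq:W}: use Taylor's formula if $|u_k|\le R/2$, and $W''(z_k)|u_k|\lesssim|J_k|$ otherwise.

The Gibbs density vanishes to infinite order at collisions. So for a Lipschitz vector field $v(u)$ whose components vanish outside $I_K$, integration by parts gives
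\begin{equation}\label{eq:ibp}
\E^K\Big[\sum_{i<j}J_{ij}v_{ij}+\sum_kJ_kv_k\Big]=T\,\E^K[\operatorname{div}v].
\end{equation}

\begin{Lem}[A priori bound]\label{lem:apriori}
Let $K\ge1$ and $L=K^{1/(1+\sigma)}$. Then $\E^K\cM\lesssim\min(L^{2/3},\sqrt T\,L^2)$. In particular $M\lesssim R^{2/3}$.
\end{Lem}

\begin{proof}
We may assume $K\le N$. Taking $v=u$ in \eqref{eq:ibp} gives $\E^K[\sum e_{ij}+\sum e_k]\le2TK$. Let $Q=\sum_i\min(u_i^2,L|u_i|)$.

If $K\le N/8$, each $i\in I_K$ is within distance $O(L)$ of at least $K$ frozen particles. By \eqref{eq:elem1}, each of these pairs has $e\gtrsim L^{-2-s}\min(u_i^2,L|u_i|)$. If $K>N/8$, then $L\asymp R$ and we use $e_k\gtrsim R^{-\sigma}u_k^2$. In both cases
\[
\E^KQ\lesssim TL^{2+s}.
\]
Since $\cM\le\sqrt Q+Q/L$, the bound $\sqrt TL^2$ follows.

Suppose that $|u_k|=t$ for some $k$ with $K/2<\hat k\le K$. The gaps of $z$ within $K/4$ indices of $k$ are $\asymp L^{-\sigma}$, and $z+u$ is increasing. Hence at least $cL^\sigma\min(t,L)$ indices $j$ have $|u_j|\ge t/2$. This gives $Q\gtrsim L^\sigma t\min(t,L)^2$, so
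\[
\E^K\max_{k\notin I_{K/2}}|u_k|\lesssim\E^K\big[(QL^{-\sigma})^{1/3}+QL^{-2-\sigma}\big]\lesssim L^{2/3}.
\]
Apply \eqref{eq:mono} with $K'=K/2$ and $f=\max_k(\pm u_k)_+$. Summing over $K,K/2,K/4,\dots$ gives the bound $L^{2/3}$.
\end{proof}

\subsection{Local energy estimate}

Given $x\in[-R,R]$ and $t\ge1$, we write
\[
D=t+d(x),\qquad r(y)=t+|y-x|,\qquad r_j=r(\xi_j).
\]
Note that $d(y)\le Dr(y)/t$. Comparing sums with integrals by \eqref{eq:xi}, we obtain
\begin{align}
\sum_jd_j^{\,a}r_j^{-p}&\lesssim D^{\sigma+a}t^{1-p}\qquad(a\ge-\sigma,\ p>1+\sigma+a),\label{eq:count1}\\
\sum_{i\ne j}r_i^{-2}|\xi_{ij}|^{-s}&\lesssim D^\sigma t^{-1}r_j^{-s}\qquad\text{for each fixed }j.\label{eq:count2}
\end{align}
In \eqref{eq:count2}, the terms with $|\xi_{ij}|\ge r_j/2$ are bounded using \eqref{eq:count1}. The other terms have $r_i\asymp r_j$ and contribute $O(r_j^{-2}(Dr_j/t)^\sigma r_j^{1-s})$, which suffices because $r_j\ge t$.

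\begin{Lem}[Local energy]\label{lem:energy}
If $t\ge1+M$, then
\[
\E\Big[\sum_{i<j}\frac{e_{ij}}{r_ir_j}+\sum_k\frac{e_k}{r_k^2}\Big]\lesssim TD^\sigma t^{-1}+M^2D^{2\sigma}t^{-2-s}.
\]
\end{Lem}

\begin{proof}
We use a cutoff of random width. Let $\tau=t+C_1\cM$, where $C_1$ is a large constant, and set
\[
\eta_k=\frac{\tau}{\tau+|\xi_k-x|},\qquad v_k=\eta_k^2u_k.
\]
Almost everywhere $\cM$ depends locally on a single coordinate, and $0\le\tau\partial_\tau\eta_k^2\le2\eta_k^2$. Hence, by \eqref{eq:count1},
\[
\operatorname{div}v\le3\sum_k\eta_k^2\lesssim\tau(\tau+d(x))^\sigma.
\]

For a pair $i<j$ let $\bar\eta=\max(\eta_i,\eta_j)$. Then $|v_{ij}-\bar\eta^2u_{ij}|\le\cM|\eta_i^2-\eta_j^2|\lesssim(\cM/\tau)\,\bar\eta\,\eta_i\eta_jz_{ij}$. By \eqref{eq:elem1},
\[
J_{ij}v_{ij}\ge\bar\eta^2e_{ij}-C\frac{\cM}{\tau}\bar\eta\,\eta_i\eta_j\big((z_{ij}^{-s}e_{ij})^{1/2}+e_{ij}\big)
\ge\frac12\bar\eta^2e_{ij}-C\frac{\cM^2}{\tau^2}\eta_i^2\eta_j^2z_{ij}^{-s},
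\]
where the second step uses $\cM/\tau\le1/C_1$. By \eqref{eq:count2} and \eqref{eq:count1}, with $\tau$ in place of $t$,
\[
\sum_{i<j}\eta_i^2\eta_j^2z_{ij}^{-s}\lesssim(\tau+d(x))^{2\sigma}\tau^{2-s}.
\]
Now \eqref{eq:ibp} gives
\[
\E\Big[\sum_{i<j}\bar\eta^2e_{ij}+\sum_k\eta_k^2e_k\Big]\lesssim\E\big[T\tau(\tau+d(x))^\sigma+\cM^2(\tau+d(x))^{2\sigma}\tau^{-s}\big].
\]
On the left, $\eta_k\ge t/r_k$. On the right, $\tau+d(x)\le D\tau/t$, and all moments of $\tau/t$ and $\cM/M$ are bounded by Borell's lemma. Dividing by $t^2$ proves the claim.
\end{proof}

\subsection{Inverting the Hessian}

Let $\A$ be the Hessian of $H$ at $z$:
\[
(\A\psi)_k=\sum_{j\ne k}g''(z_{kj})(\psi_k-\psi_j)+W''(z_k)\psi_k.
\]

\begin{Lem}[Duality]\label{lem:stein}
For every deterministic $\psi\in\R^N$,
\[
\E|\langle\A\psi,u\rangle|\lesssim\sqrt{T\langle\A\psi,\psi\rangle}+\E\Big[\sum_{i<j}\frac{|\psi_{ij}|}{z_{ij}}e_{ij}+\sum_k\frac{|\psi_k|}Re_k\Big].
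\]
\end{Lem}

\begin{proof}
Let $Y=\langle\A\psi,u\rangle$. By \eqref{eq:elem2}, $\sum J_{ij}\psi_{ij}+\sum J_k\psi_k=Y+\mathcal R$, where $|\mathcal R|$ is at most a constant times the bracket in the statement. For $a>0$ let $f(Y)=\max(-1,\min(Y/a,1))$. Then $|Y|\le a+Yf(Y)$. Using \eqref{eq:ibp} with $v=f(Y)\psi$, we get
\[
\E|Y|\le a+\frac Ta\langle\A\psi,\psi\rangle+\E|\mathcal R|.
\]
It remains to optimize over $a$.
\end{proof}

To a point $w$ with $\operatorname{Im}w\ge0$ we associate the nearest point $x$ of $[-R,R]$ and the distance $t=|w-x|$. We always assume $t\ge1$, and we define $D$ and $r$ as above. Then $|w-y|\asymp r(y)$ on $[-R,R]$. If $|w|\le2R$, then also $r\lesssim R$ and $|\Omega(w)|\asymp D^\sigma$.

\begin{Lem}[Approximate inverse]\label{lem:inverse}
Let $|w|\le2R$, $\psi(y)=\dfrac1{\kappa(y)(w-y)}$ and $\psi_k=\psi(\xi_k)$. Then
\[
\sum_k\Big|\alpha^{-2-s}(\A\psi)_k-\frac{\Omega(w)}{(w-\xi_k)^{2+s}}\Big|\lesssim D^{\sigma+s}t^{-1-s}.
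\]
\end{Lem}

\begin{proof}
Write $\psi(y)=\psi(\xi_k)+\psi'(\xi_k)(y-\xi_k)+q_k(y)(y-\xi_k)^2$. The Leibniz rule for divided differences and \eqref{eq:rho} give
\begin{equation}\label{eq:divided}
|\psi'(\xi_k)|\lesssim\frac1{r_k^2},\qquad\frac{|\psi_{ij}|}{z_{ij}}\lesssim\frac1{r_ir_j},\qquad|q_k(y)|\lesssim\frac1{r_k^2\,r(y)},\qquad|q_k'(y)|\lesssim\frac1{r_k^2\,r(y)^2}.
\end{equation}
Put $\Theta_k(y)=(1+s)q_k(y)|y-\xi_k|^{-s}$. Since $yg''(y)=-(1+s)g'(y)$, the ground state equation gives the exact identity
\[
\sum_{j\ne k}g''(z_{kj})(z_k-z_j)=(1+s)W'(z_k).
\]
Using it, and its continuous version from \eqref{eq:rho}, we find
\begin{align*}
(\A\psi)_k&=(1+s)\alpha W'(z_k)\psi'(\xi_k)+W''(z_k)\psi_k-\alpha^{2+s}\sum_{j\ne k}\Theta_k(\xi_j),\\
\Lambda(\varrho\psi)(\xi_k)&=(1+s)W'(\xi_k)\psi'(\xi_k)+W''(\xi_k)\psi_k-\int\Theta_k\,\varrho.
\end{align*}
By \eqref{eq:poisson}, the second line equals $\Omega(w)(w-\xi_k)^{-2-s}$. We divide the first line by $\alpha^{2+s}$ and compare the two lines term by term.

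By \eqref{eq:W}, the coefficients of $\psi'(\xi_k)$ differ by $O(1)$, and those of $\psi_k$ differ by $O(1/R)$. These terms contribute $O(\sum_kr_k^{-2})=O(D^\sigma/t)$. This is acceptable because $t\le D$.

It remains to compare the sum with the integral. The points $\xi_j$ cut $[-R,R]$ into cells. Assign to each $j>k$ the cell on its right, and to each $j<k$ the cell on its left. The $\varrho$-mass of this cell is $1+O(\varepsilon_j)$. Let $U_k$ be the union of the two cells adjacent to $\xi_k$, each of which has length $\asymp d_k^{-\sigma}$. Then
\[
\Big|\sum_{j\ne k}\Theta_k(\xi_j)-\int\Theta_k\varrho\Big|\lesssim\sum_{j\ne k}\varepsilon_j|\Theta_k(\xi_j)|+\int_{[-R,R]\setminus U_k}|\Theta_k'|+\int_{U_k}|\Theta_k|\varrho.
\]
We have $|\Theta_k'(y)|\lesssim r_k^{-3}|y-\xi_k|^{-1-s}$ if $|y-\xi_k|\le r_k/2$, and $|\Theta_k'(y)|\lesssim r_k^{-2-s}r(y)^{-2}$ otherwise. So the two integrals are $O(d_k^{s\sigma}r_k^{-3}+t^{-1}r_k^{-2-s})$. By \eqref{eq:count1}, their sum over $k$ is $O(D^{\sigma+s\sigma}t^{-2})$, which is acceptable.

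Finally, \eqref{eq:count2} gives
\[
\sum_k\sum_{j\ne k}\varepsilon_j|\Theta_k(\xi_j)|\lesssim D^\sigma t^{-1}\sum_j\big(d_j^{-\theta}+R^{\sigma-1}\big)r_j^{-2\sigma}.
\]
Since $1-\sigma<\theta<\sigma$, \eqref{eq:count1} gives $\sum_jd_j^{-\theta}r_j^{-2\sigma}\lesssim D^{\sigma-\theta}t^{-s}\le(D/t)^s$. Since $d(y)\le D+r(y)$, we also have
\[
R^{\sigma-1}\sum_jr_j^{-2\sigma}\lesssim R^{\sigma-1}\big(D^\sigma t^{-s}+R^{1-\sigma}\big)\lesssim(D/t)^s.\qedhere
\]
\end{proof}

We combine the last three lemmas to control the Stieltjes transform of the displacements,
\[
S(w)=\sum_k\frac{u_k}{w-\xi_k}.
\]

\begin{Prop}\label{prop:S}
If $t\ge1+M$, then $\E|S'(w)|\lesssim\m\,\big(D^st^{-1}+MD^\sigma t^{-2}\big)$.
\end{Prop}

\begin{proof}
Let $\Phi(w)=\sum_ku_k(w-\xi_k)^{-2-s}$, and suppose first that $|w|\le2R$. Take $\psi$ from Lemma \ref{lem:inverse}. By that lemma and \eqref{eq:count1}, $\|\psi\|_\infty\|\A\psi\|_1\lesssim D^{2\sigma}t^{-2-s}$. Apply Lemma \ref{lem:stein} to the real and imaginary parts of $\psi$, and bound its last term by \eqref{eq:divided} and Lemma \ref{lem:energy}. This gives
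\[
D^\sigma\,\E|\Phi(w)|\lesssim MD^{\sigma+s}t^{-1-s}+\sqrt TD^\sigma t^{-1-s/2}+TD^\sigma t^{-1}+M^2D^{2\sigma}t^{-2-s}.
\]
Hence
\begin{equation}\label{eq:Phi}
\E|\Phi(w)|\lesssim\m\,t^{-1-s}\big(D^s+MD^\sigma/t\big).
\end{equation}
The function $w^{2+s}\Phi(w)=\sum_ku_k(1-\xi_k/w)^{-2-s}$ extends holomorphically to $\{|w|>R\}\cup\{\infty\}$, and it commutes with complex conjugation. Its expected modulus is subharmonic, so on $\{|w|\ge2R\}$ it is largest on the circle $|w|=2R$. On that circle $t\ge R\ge1+M$, by Lemma \ref{lem:apriori}. Thus \eqref{eq:Phi} also holds for $|w|\ge2R$.

For $a\ne0$ with $\operatorname{Im}a\ge0$, the integral $\int_0^\infty p^{s-1}(a+\ii p)^{-2-s}\dd p$ is a fixed nonzero multiple of $a^{-2}$. Therefore
\[
|S'(w)|\lesssim\int_0^\infty p^{s-1}|\Phi(w+\ii p)|\dd p.
\]
At the point $w+\ii p$, the distance to $[-R,R]$ is at least $t$ and is $\asymp t+p$. The parameter $D$ of that point is $O(D(t+p)/t)$. Inserting \eqref{eq:Phi} and integrating in $p$ proves the claim.
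\end{proof}

\subsection{From averages to single particles}

\begin{Prop}\label{prop:point}
There are $L_0,\delta_0>0$ such that $\E|u_k|\lesssim\m\,d_k^{-2\delta_0}$ whenever $d_k\ge L_0(1+M)^{4/3}$.
\end{Prop}

\begin{proof}
Let $L=d(\xi_k)\asymp d_k$, and let $t_n=(1+M)L^{n/12}$ for $n=1,2,3$. For $L_0$ large, $t_3\le L$.

\emph{Step 1: an average around $k$.} Let $w_0=\xi_k+\ii t_1$. Define $\bar u=\sum_jp_ju_j$, where the $p_j$ are proportional to $|w_0-\xi_j|^{-2}$ and sum to $1$. Since $\sum_j|w_0-\xi_j|^{-2}\asymp L^\sigma/t_1$, we have $|\bar u|\asymp L^{-\sigma}|\operatorname{Im}S(w_0)|$.

Let $\pm R$ be the endpoint nearest to $\xi_k$. Integrate $S'$ along the polygonal path through $w_0$, $\xi_k+\ii L$, $\pm(R+L)+\ii L$ and $\pm(R+L)$. Along this path $D\asymp L$, and $S$ is real at its last point. Proposition \ref{prop:S} gives
\[
\E|\bar u|\lesssim\m\big(L^{\sigma-1}\log L+M/t_1\big)\le\m\big(L^{\sigma-1}\log L+L^{-1/12}\big).
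\]
By \eqref{eq:count1}, the indices with $|\xi_{kj}|>t_2$ have total weight $O(t_1/t_2)=O(L^{-1/12})$. They contribute $O(ML^{-1/12})$ to $\E|\bar u-u_k|$. It therefore suffices to prove
\begin{equation}\label{eq:morrey}
\E|u_j-u_k|\lesssim\m L^{-s/24}\qquad\text{when }|\xi_{kj}|\le t_2.
\end{equation}

\emph{Step 2: oscillation near $k$.} Put $\mathfrak e=\m^2t_3^{-s}$. By Lemma \ref{lem:energy} with $t=t_3$, the sum of $\E e_{ii'}$ over the pairs within distance $t_3$ of $\xi_k$ is
\[
O\big(TL^\sigma t_3+M^2L^{2\sigma}t_3^{-s}\big)=O(L^{2\sigma}\mathfrak e).
\]
Here we used $Tt_3^{1+s}\le T(1+M)^2L^{\sigma/2}\lesssim\m^2L^\sigma$.

Let $l_0=\mathfrak e^{1/(2-s)}$. Then $l_0\lesssim1+M$, so $l_0\le t_2$. Consider a block $\mathcal B$ of $n$ consecutive indices, located within distance $O(t_2)$ of $\xi_k$, such that $l=nL^{-\sigma}\ge l_0$. The gaps in this block are $\asymp L^{-\sigma}$. By \eqref{eq:elem1} and the Cauchy--Schwarz inequality,
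\[
\frac1{n^2}\sum_{i,i'\in\mathcal B}\E|u_{ii'}|\lesssim\sqrt{l^s\mathfrak e}+l^{s-1}\mathfrak e\lesssim\sqrt{l^s\mathfrak e}.
\]
So the mean of $u$ over $\mathcal B$, and its mean over any sub-block of comparable size, differ by $O(\sqrt{l^s\mathfrak e})$ in $L^1$.

Let $n_0=\lceil l_0L^\sigma\rceil$. Let $u_j^+$ and $u_j^-$ be the means of $u$ over the $n_0$ indices that start, respectively end, at $j$. Let $u_*$ be the mean of $u$ over all indices within distance $Ct_2$ of $\xi_k$, with $C$ large. Double the blocks repeatedly and sum the resulting geometric series, using $s>0$. This gives
\[
\E|u_j^\pm-u_*|\lesssim\sqrt{t_2^s\mathfrak e}.
\]
If $n_0=1$, then $u_j=u_j^\pm$. Otherwise $n_0L^{-\sigma}\le2l_0$, and since $z+u$ is increasing,
\[
u_j^--Cl_0\le u_j\le u_j^++Cl_0.
\]
Moreover $l_0=\sqrt{l_0^s\mathfrak e}\le\sqrt{t_2^s\mathfrak e}=\m L^{-s/24}$. Thus $\E|u_j-u_*|\lesssim\m L^{-s/24}$ in both cases. The same bound holds for $j=k$, and \eqref{eq:morrey} follows.
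\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $L\ge L_0(1+M)^{4/3}$ and $K=L^{1+\sigma}$. Use Proposition \ref{prop:point} and Borell's lemma with a fixed large exponent $p$:
\begin{equation}\label{eq:outer}
\E\max_{k\notin I_K}|u_k|\le\Big(\sum_{k\notin I_K}\E|u_k|^p\Big)^{1/p}\le C\m L^{-\delta_0}.
\end{equation}
By \eqref{eq:mono} with $f=\max_k(\pm u_k)_+$, we get $M\le2C\m L^{-\delta_0}+2\E^K\cM$. After increasing $L_0$, this gives
\[
M\le\sqrt T+4\,\E^K\cM.
\]
Choose $L=L_0(1+M)^{4/3}$. The first bound of Lemma \ref{lem:apriori} gives $M\lesssim(1+M)^{8/9}$, so $M\lesssim1$. Then $L\lesssim1$, and the second bound of that lemma gives $M\lesssim\sqrt T$. This proves the theorem for bounded $K$. For larger $K$ it follows from \eqref{eq:outer}, with $\delta=\delta_0/(1+\sigma)$.
\end{proof}

\section{Universality: proof of Theorems \ref{thm:main} and \ref{thm:low}}\label{sec:limit}

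We treat both theorems at once. Assume that $b_N\to\beta\in(0,\infty]$ and put $v=u/\sqrt T$. For $\beta<\infty$, let $\mu^K$ be the law of $\sqrt\beta\,(u_1,\dots,u_K)$ under $\Q_\beta^K$. For $\beta=\infty$, let $\mu^K$ be the centered Gaussian law with covariance $(\A^K)^{-1}$.

\begin{Lem}[The frozen model]\label{lem:frozen}
For each integer $K$, the law of $(v_1,\dots,v_K)$ under $\P^K$ converges to $\mu^K$ as $N\to\infty$.
\end{Lem}

\begin{proof}
Passing to a subsequence, we may assume that the gaps of $z$ at the opposite edge converge as well. Fix $v$ supported in $I_K$, and divide \eqref{eq:bregman} by $T$. The terms containing $W$ are $O(R^{-\sigma})$. For large $n$, the pairs with $i\le K$ and $j>n$ contribute $O(\sum_{j>n}j^{-(2+s)/(1+\sigma)})$, uniformly in $N$. The same holds at the opposite edge.

By Theorem \ref{thm:ground}, the exponent therefore converges, for almost every $v$, to the sum of a function of the last $K$ coordinates and a function of the first $K$. The latter is $\beta\cH(v/\sqrt\beta)$ if $\beta<\infty$, and $\frac12\langle\A^Kv,v\rangle$ if $\beta=\infty$. The nearest-neighbour terms bound the exponent below by $c\sum_a\min(h_a(v)^2,|h_a(v)|)$. Dominated convergence completes the proof.
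\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:low}]
Let $f:\R^m\to\R$ be bounded, nondecreasing and $1$-Lipschitz for the supremum norm. By \eqref{eq:mono} and Theorem \ref{thm:rigid}, $|\E f(v)-\E^Kf(v)|\lesssim K^{-\delta}$. By Lemma \ref{lem:frozen},
\[
\limsup_{N\to\infty}\Big|\E f(v)-\int f\dd\mu^K\Big|\lesssim K^{-\delta}\qquad(K\ge m).
\]
Hence $\lim_N\E f(v)$ and $\lim_K\int f\dd\mu^K$ exist and are equal. Every smooth compactly supported function is a linear combination of such functions $f$.

Next, \eqref{eq:mono} gives $\E^K\cM\le4M\lesssim\sqrt T$. By Fatou's lemma,
\begin{equation}\label{eq:tight}
\sup_K\int\max_{k\le K}|v_k|\dd\mu^K<\infty.
\end{equation}
Both families of laws are therefore tight, and they have the same weak limit. This limit does not depend on $V$, because $\mu^K$ does not. It exists for every $\beta$, since we may take any $V$ and any sequence $b_N\to\beta$. All moments of $\cM/\sqrt T$ are bounded by Borell's lemma, so moments converge.

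For $\beta<\infty$, we write $(x_1^*-x_k)/\ell_N=z_k-z_1+u_k$ and use Theorem \ref{thm:ground}. This gives Theorem \ref{thm:main}. For $\beta=\infty$, a weak limit of centered Gaussian vectors is a centered Gaussian vector, and the covariances converge. Finally $(\A^K)^{-1}_{11}\ge1/\A^K_{11}$, and $\A_{11}^K=\sum_{j\ge2}g''(\zeta_j)$ does not depend on $K$. Thus $G_s(1,1)>0$.
\end{proof}

\section{Large deviations of the limit law: proof of Theorem \ref{thm:tails}}\label{sec:tails}

Fix $\beta$ and write $\Q^K=\Q_\beta^K$. The bounds below are uniform in large $K$, so they pass to $\Q_\beta$ after changing $t$ by at most $1$. By \eqref{eq:tight}, there is $C_0$ such that $\Q^K(\max_k|u_k|\le C_0)\ge\frac12$ for all $K$. Lemma \ref{lem:mono} then gives
\begin{equation}\label{eq:lower}
\Q^K(\pm u_1\ge t)\ge\tfrac12\,\Q^{K'}(\pm u_1\ge t+C_0)\qquad(K'\le K).
\end{equation}
We set $\varrho_0(y)=y_+^\sigma/\pi$. By Theorem \ref{thm:ground}, the measures $t^{-1-\sigma}\sum_k\delta_{\zeta_k/t}$ converge vaguely to $\varrho_0(y)\dd y$ as $t\to\infty$.

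\subsection{Right deviation}

Put $y_i=\zeta_i+u_i$. For $u$ supported in $\{1,\dots,K\}$,
\[
\cH(u)=\sum_{i<j\le K}g(y_{ij})+\sum_{i\le K}W_K(y_i)+\text{const},\qquad W_K(y)=a_Ky+\sum_{j>K}\Delta(-y;\zeta_j).
\]
Indeed, both sides have the same Hessian. By \eqref{eq:zeta}, a single constant $a_K$ makes the gradient of the right side vanish at $\zeta$.

Consider the gas of $K-1$ particles in the potential $W_K$. The law of $(y_2,\dots,y_K)$ given $y_1$ is obtained from it by adding a nonincreasing one-body potential. The law of $(y_1,\dots,y_{K-1})$ given $y_K$ is obtained by adding a nondecreasing one. By the Holley--Preston inequality, the law of $(y_2,\dots,y_K)$ given any value of $y_1$ dominates the unconditional law of $(y_1,\dots,y_{K-1})$. With $C_2=C_0+\sup_ah_a(\zeta)$, this gives
\[
\Q^K\big(u_j\ge-C_2\text{ for all }j\ge2\ \big|\ u_1\big)\ge\tfrac12.
\]
Combining this with Lemma \ref{lem:mono} and \eqref{eq:lower}, we obtain
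\[
\tfrac12\,\Q^1(-u_1\ge t+C_0)\le\Q^K(-u_1\ge t)\le2\,\Q^1(-u_1\ge t-C_2).
\]
Under $\Q^1$, the density of $-u_1$ is proportional to $e^{-\beta f(t)}$, where $f(t)=\sum_{j\ge2}\Delta(t;\zeta_j)$. As $t\to\infty$,
\[
f''(t)=\sum_{j\ge2}\frac{1+s}{(\zeta_j+t)^{2+s}}\sim\int_0^\infty\frac{(1+s)\varrho_0(y)}{(y+t)^{2+s}}\dd y=\frac{\Gamma(\sigma)\Gamma(1+\sigma)}{\pi\Gamma(2\sigma)}\,t^{-\sigma}.
\]
Thus $f(t)\sim c_+t^{2-\sigma}$. Since $2-\sigma=(3-s)/2$, this proves the first half of Theorem \ref{thm:tails}.

\subsection{Left deviation}

For $\varphi:[0,\infty)\to\R$ define
\[
\cJ(\varphi)=\iint_{0<x<y}\Delta\big(\varphi(y)-\varphi(x);y-x\big)\varrho_0(x)\varrho_0(y)\dd x\dd y.
\]
Let $\mathcal C$ be the set of compactly supported Lipschitz functions with $\varphi(0)=1$ and $\operatorname{ess\,inf}\varphi'>-1$.

\subsubsection{The variational problem}

\begin{Lem}\label{lem:var}
$\inf_{\mathcal C}\cJ=c_-$.
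\end{Lem}

\begin{proof}
Let $\varphi\in\mathcal C$ and $X(y)=y+\varphi(y)$. The function $f=X_\#\varrho_0-\varrho_0$ is bounded and compactly supported, and it equals $-\varrho_0$ on $(-\infty,1)$. Write $\|f\|_g^2=\iint g(x-y)f(x)f(y)\dd x\dd y$. We claim that $\cJ(\varphi)=\frac12\|f\|_g^2$.

To see this, replace $\varrho_0$ by $\varrho_n=\pi^{-1}(y(1-y/n))_+^\sigma$ in the definitions of $\cJ$ and $f$. By fact (b), $U_n=g*\varrho_n$ satisfies $U_n''=O(n^{-\sigma})$ on $(0,n)$. Expanding the square gives
\[
\cJ_n(\varphi)=\tfrac12\|f_n\|_g^2+\int\big(U_n\circ X-U_n-U_n'\varphi\big)\varrho_n.
\]
The last term is $O(n^{-\sigma})$, and the claim follows as $n\to\infty$.

The Fourier transform of $g$ is $c_g|p|^{2\sigma-2}$, with $c_g=\pi/(\Gamma(2\sigma)\sin\pi\sigma)$. Let $\mathcal If=f*y_+^{-\sigma}/\Gamma(1-\sigma)$. The multiplier of $\mathcal I$ has modulus $|p|^{\sigma-1}$, so $\|f\|_g^2=c_g\|\mathcal If\|_{L^2}^2$. The value $\mathcal If(y)$ depends only on the restriction of $f$ to $(-\infty,y)$. Hence $\mathcal If(y)=-\Gamma(1+\sigma)y/\pi$ on $(0,1)$, and
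\[
\cJ(\varphi)\ge\frac{c_g}2\cdot\frac{\Gamma(1+\sigma)^2}{3\pi^2}=c_-.
\]

For the reverse inequality we use the edge form of the hard wall profile of \cite{K21}:
\[
\nu_*=\pi^{-1}\big[(y-1)_+^\sigma+\sigma(y-1)_+^{\sigma-1}\big],\qquad f_*=\nu_*-\varrho_0.
\]
Then $f_*\in L^1\cap L^2$, $\int f_*=0$, and $\mathcal If_*=0$ on $(1,\infty)$. So $\frac12\|f_*\|_g^2=c_-$. Let $\nu_n$ equal $\min(\nu_*,n(y-1)_+^\sigma)$ on $[0,n]$ and $\varrho_0$ beyond $n$. Add to it a multiple $o(1)\mathbf 1_{[2,3]}$, so that $\int(\nu_n-\varrho_0)=0$. The increasing map that sends $\varrho_0$ to $\nu_n$ is bi-Lipschitz, sends $0$ to $1$, and is the identity beyond $n$. It therefore comes from an element of $\mathcal C$. Finally $\nu_n-\varrho_0\to f_*$ in $L^1\cap L^2$, where $\|\cdot\|_g$ is continuous.
\end{proof}

\subsubsection{Lower bound}

Fix $\varphi\in\mathcal C$, on which constants may now depend. Put $v_k=t\varphi(\zeta_k/t)$. This sequence is supported in $\{1,\dots,K'\}$ for some $K'\asymp t^{1+\sigma}$. The quantity $t^{-3}\cH(v)$ is a Riemann sum for $\cJ(\varphi)$. The function $\Delta(\varphi(y)-\varphi(x);y-x)$ is $O(\min(|x-y|^{-s},|x-y|^{-2-s}))$, and it vanishes for large $x$. Together with the gap asymptotics of $\zeta$, this controls the sum near the diagonal and at infinity. Hence $t^{-3}\cH(v)\to\cJ(\varphi)$.

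The first $K'$ gaps of $\zeta+v$ are at least $c(K')^{-1/2}$. On the cube $v+[0,(K')^{-3}]^{K'}$ we thus have $|\partial_i\cH|\lesssim(K')^2$, so $\cH\le\cH(v)+C$ there. We also have $u_1\ge t$ on this cube. Keeping only the nearest-neighbour terms of $\cH$ shows that the normalizing constant of $\Q^{K'}$ is at most $C^{K'}$. Therefore
\[
\log\Q^{K'}(u_1\ge t)\ge-\beta\cH(v)-CK'\log K'=-\beta t^3\big(\cJ(\varphi)+o(1)\big).
\]
By \eqref{eq:lower} and Lemma \ref{lem:var}, $\liminf_{t\to\infty}t^{-3}\log\Q_\beta(u_1>t)\ge-\beta c_-$.

\subsubsection{Upper bound}

Let $K$ satisfy $\zeta_{K+1}>t$. Let $v$ be the unique minimizer of $\cH$ among the sequences supported in $\{1,\dots,K\}$ with $v_1=t$. Then $\partial_k\cH(v)=0$ for $2\le k\le K$, and $\partial_1\cH(v)\ge0$ by convexity.

\emph{Step 1: $v$ is nonincreasing.} Since $\cH(v_+)\le\cH(v)$, we have $v\ge0$. So $h_a(\zeta+v)\le h_a(\zeta)$ for $a\ge K$. For $a<K$, equation \eqref{eq:zeta} gives
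\[
h_a(\zeta+v)\,\Lambda_a(\zeta+v)=\partial_a\cH(v)-\partial_{a+1}\cH(v)\ge0.
\]
If $\max_ah_a(\zeta+v)/h_a(\zeta)$ were larger than $1$, it would be attained at some $a<K$. Lemma \ref{lem:gap} would then give $\Lambda_a(\zeta+v)<0$, a contradiction.

\emph{Step 2: reduction to the minimal energy.} By Step 1, $\zeta_{ij}+v_{ij}\le\zeta_{ij}$ for $i<j$. Recall that $\Delta$ is nonincreasing in its second argument. So for $u$ supported in $\{1,\dots,K\}$ with $u_1\ge0$,
\[
\cH(v+u)=\cH(v)+\partial_1\cH(v)u_1+\sum_{i<j}\Delta(u_{ij};\zeta_{ij}+v_{ij})\ge\cH(v)+\cH(u).
\]
Integrating over these $u$ gives $\Q^K(u_1\ge t)\le e^{-\beta\cH(v)}$.

\emph{Step 3: the minimal energy.} It remains to show that $\liminf t^{-3}\cH(v)\ge c_-$ as $t\to\infty$, for any choice of $K=K(t)$. We may assume $\cH(v)\lesssim t^3$. Let $\varphi_t$ interpolate the points $(\zeta_k/t,v_k/t)$ linearly. This function is nonincreasing, $1$-Lipschitz and compactly supported, and $\varphi_t(0)=1$.

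Since $v_{ij}\le0$, we have $\Delta(v_{ij};\zeta_{ij})\ge\frac12g''(\zeta_{ij})v_{ij}^2$. For $y\ge1$, the pairs with $\zeta_i\le ty$ and $2ty\le\zeta_j\le3ty$ therefore give
\[
\cH(v)\gtrsim t^3y\,\big(\varphi_t(y)-\varphi_t(2y)\big)^2.
\]
Summing over $y,2y,4y,\dots$, we find $\varphi_t(y)\lesssim y^{-1/2}$. Along a subsequence, $\varphi_t$ thus converges uniformly to a function $\varphi$ that tends to $0$ at infinity.

Let $\varphi^\varepsilon=(1-\varepsilon)(\varphi-\varepsilon)_+$. Applied to $\varphi_t$, this operation keeps the sign of every increment and reduces its modulus, so it lowers the energy. Fatou's lemma gives
\[
\liminf t^{-3}\cH(v)\ge\cJ(\varphi^\varepsilon).
\]
With $a=(1-\varepsilon)^2$, the function $y\mapsto\varphi^\varepsilon(ay)/a$ belongs to $\mathcal C$. By scaling and Lemma \ref{lem:var}, $\cJ(\varphi^\varepsilon)\ge a^3c_-$. Letting $\varepsilon\to0$ completes the proof of Theorem \ref{thm:tails}. \qed

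\end{document}
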